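\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\co}{co}

\title{The Optimal Complexity of Gradient and Function Sampling\\ for Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient sampling methods stop when a convex combination of gradients taken in a ball of radius $\delta$ has norm at most $\epsilon$. For an $L$-Lipschitz function with initial gap $\Delta$, such a point can be found in any dimension with $O(\Delta L^2\delta^{-1}\epsilon^{-3})$ gradients, even noisy ones. We determine when exact function values and derivatives can improve this rate. Set $\kappa=L/\epsilon$ and $T=\Delta/(\delta\epsilon)$, so that the rate is $\kappa^2T$. In high dimension, every randomized method needs $\Omega(\kappa^2T^{1-C/\kappa^2})$ iterations, even if it evaluates all derivatives at superpolynomially many points per iteration. Hence the rate $\delta^{-1}\epsilon^{-3}$ is optimal whenever $\log T=O(\kappa^2)$. This condition is also necessary: a new method, which uses function values to test extrapolated steps, needs only $o(\kappa^2T)$ evaluations when $\kappa^{-2}\log T\to\infty$.
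\end{abstract}

\noindent\textbf{Key words.} nonsmooth nonconvex optimization, gradient sampling, Goldstein stationarity, oracle complexity, lower bounds

\smallskip
\noindent\textbf{AMS subject classifications.} 65K10, 68Q25, 90C26

\section{Introduction}

Few methods come with a guarantee when the objective function is only known to be Lipschitz continuous. The best known one is the \emph{Gradient Sampling} (GS) algorithm~\cite{BLO05,KWL07}, which implements an idea of Goldstein~\cite{GOL77}. It collects gradients in a ball of radius $\delta$ around the current iterate and computes their shortest convex combination. This vector is used as a search direction unless its norm is at most $\epsilon$. In that case it certifies that the iterate is $(\delta,\epsilon)$-stationary.

GS uses many evaluations, and much work has gone into making it faster. Helou, Santos and Sim\~oes~\cite{HSS18} added function values and second-order information to the sampled gradients. For finite max-functions and under suitable hypotheses, they proved that some of their iterations reduce either the error or the optimality certificate superlinearly. Other fast local methods for structured problems appear in~\cite{CD22,DJ22,GU26}.

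For general Lipschitz functions, Zhang et al.~\cite{ZLJSJ20} obtained the first bound that does not depend on the dimension. Up to a logarithm, it is
\begin{equation}\label{eq:rate}
O\!\left(\frac{\Delta L^2}{\delta\epsilon^3}\right)
\end{equation}
evaluations, where $L$ is the Lipschitz constant and $\Delta$ is the initial gap. The bound was extended to the ordinary gradient oracle in~\cite{DDLPY22,TZS22}. Cutkosky, Mehta and Orabona~\cite{CMO23} then attained~\eqref{eq:rate} with noisy gradients and no function values. So the best general rate makes no use of exact information. Can exact function values, higher derivatives or large samples produce the certificate faster?

The lower bounds known to us leave this question open. The rate~\eqref{eq:rate} has a matching lower bound for stochastic oracles~\cite{CMO23}, but that bound is derived from~\cite{ACD23} and depends on the noise. Deterministic methods admit no dimension-free bound~\cite{JKLSZ23}, and getting close to a point with a small subgradient is intractable~\cite{KS22a}. For randomized methods that seek $(\delta,\epsilon)$-stationary points with an exact oracle, Kornowski and Shamir~\cite{KS22b} proved bounds of order $\epsilon^{-2}$ and $\log(1/\delta)$.

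This paper answers the question. Throughout, we write
\[
\kappa:=\frac{L}{\epsilon},\qquad T:=\frac{\Delta}{\delta\epsilon},\qquad \Lambda:=\frac{\log T}{\kappa^2}.
\]
Let $Q$ be the dimension-free randomized complexity of finding a $(\delta,\epsilon)$-stationary point from exact values and gradients. We prove that, whenever $\kappa$ and $T$ exceed an absolute constant,
\begin{equation}\label{eq:main}
c\,\exp(-C\Lambda)\,\frac{\Delta L^2}{\delta\epsilon^3}\;\le\;Q\;\le\;C\,\exp\big(-c\Lambda^{1/3}\big)\,\frac{\Delta L^2}{\delta\epsilon^3}.
\end{equation}
Therefore, \emph{the rate~\eqref{eq:rate} is optimal up to a constant factor if and only if $\Lambda$ stays bounded}. For fixed $L$ and $\Delta$, this covers every sampling radius down to $\exp(-O(\epsilon^{-2}))$. In particular, the complexity for $\delta=\epsilon$ is $\Theta(\epsilon^{-4})$. The lower bound holds for $C^\infty$ functions and for oracles of any order. Moreover, it counts iterations, each of which may contain superpolynomially many samples.

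Both inequalities in~\eqref{eq:main} come from one geometric fact. A descent path of slope $\epsilon$ for an $L$-Lipschitz function can be unpredictable at about $\kappa^2$ dyadic scales, and on average at no more. This is an instance of the principle that a rectifiable curve is nearly straight at most scales, cf.~\cite{JON90}. The upper bound exploits the straight pieces. The lower bound starts from a curve that is as unpredictable as possible and turns it into a function whose variables must be discovered one after another. The final step, which hides such a chain of variables by a random rotation, is standard~\cite{CDHS20,NEM94}.

We use the following notation:
\begin{itemize}[itemsep=0pt]
\item $\|\cdot\|$ is the Euclidean norm and $\B(x,r)$ is the closed ball of center $x$ and radius $r$;
\item $x^+$ is the componentwise positive part, and inequalities between vectors are componentwise;
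\item $\mathbf 1$ is a vector of ones and $\co$ denotes the convex hull;
\item $\dd f(x;v):=\liminf_{\sigma\downarrow0}\,[f(x+\sigma v)-f(x)]/\sigma$;
\item $c$ and $C$ are positive absolute constants that may change between occurrences, and the constants in $O(\cdot)$ are absolute.
\end{itemize}

\section{Basic concepts and the sampling step}

We consider the problem of minimizing a function in the class
\[
\mathcal F_n(L,\Delta):=\{f:\R^n\to\R~|~f\text{ is $L$-Lipschitz and } f(0)-\inf f\le\Delta\}.
\]
Let $\overline\partial f(x)$ be the Clarke subdifferential~\cite{CRK90}. It contains $\nabla f(x)$ whenever this gradient exists, which happens almost everywhere.

\begin{definition}[$(\delta,\epsilon)$-stationary point]
The $\delta$-subdifferential of $f$ at $x$ is the set $\overline\partial_\delta f(x):=\co\overline\partial f(\B(x,\delta))$. The point $x$ is $(\delta,\epsilon)$-stationary if this set contains a vector of norm at most $\epsilon$.
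\end{definition}

\begin{definition}[Oracles, complexity]
The \emph{first-order oracle} returns $f(x)$ and, when it exists, $\nabla f(x)$. An oracle is \emph{local} if it gives the same answer at $x$ for any two functions that agree in a neighborhood of $x$. In each \emph{iteration}, a randomized algorithm submits a finite set of points to the oracle. These points, and the final output, are measurable functions of a random seed and of the earlier answers.

We denote by $Q$ the least number with the following property. For every $n$, some randomized algorithm calls the first-order oracle at no more than $Q$ points and, for each $f\in\mathcal F_n(L,\Delta)$, outputs a $(\delta,\epsilon)$-stationary point with probability at least $2/3$.
\end{definition}

Our method is built on the following sampling step. It is a minor variant of the procedures in~\cite{DDLPY22,TZS22,ZLJSJ20}.

\begin{algo}[Sampling step at $x$, with $f(x)$ known]\label{alg:step}
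\leavevmode
\begin{itemize}[leftmargin=1.9cm,itemsep=1pt]
\item[\textbf{Step 0.}] Draw $\xi$ uniformly from $\B(0,\delta/(16\kappa))$ and set $g=\nabla f(x+\xi)$.
\item[\textbf{Step 1.}] If $\|g\|\le\epsilon$, halt the whole computation and output $x$.
\item[\textbf{Step 2.}] Set $d=-\delta g/(2\|g\|)$. If $f(x+d)\le f(x)-\epsilon\delta/8$, return $d$.
\item[\textbf{Step 3.}] Draw a new $\xi$ as in Step 0 and, independently, $t$ uniformly from $[0,1]$. Replace $g$ by the shortest vector on the segment from $g$ to $\nabla f(x+\xi+td)$, and go to Step 1.
\end{itemize}
\end{algo}

The next result is essentially known. Its proof is given in the Appendix.

\begin{lemma}\label{lem:step}
Let $f$ be $L$-Lipschitz and $\kappa\ge1$. With probability one, Algorithm~\ref{alg:step} is well defined and keeps $g\in\overline\partial_\delta f(x)$. Its expected number of oracle calls is at most $66\kappa^2$.
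\end{lemma}

Starting from the origin, at most $8T$ consecutive sampling steps can return a vector $d$. Repeating the step therefore gives the rate $O(\kappa^2T)$, which is~\eqref{eq:rate}.

\section{Motivation and the new algorithm}

\subsection{Motivational example}

Suppose that $k$ consecutive sampling steps are mutually orthogonal, so that none of them says anything about the next one. Together they decrease $f$ by at least $k\epsilon\delta/8$, but they move the iterate by only $\sqrt k\,\delta/2$. The Lipschitz condition then forces $k\le16\kappa^2$. For the same reason, the chain functions of~\cite{CDHS20} cannot serve as hard instances for large $T$: their Lipschitz constants grow like the square root of their length.

Long descent paths must therefore be partly predictable, and function values can detect this. Let $a$ and $b$ be two consecutive displacements from $x$. Before computing $b$, one evaluation tells us whether $x+2a$ is about as good as $x+a+b$ is guaranteed to be. If it is, we skip the computation of $b$. If it is not, then $b$ is far from $a$, and the parallelogram law shows that $a+b$ is unusually short. The second outcome cannot occur at too many scales.

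\subsection{New algorithm}

An \emph{$(h,\ell)$-procedure} is a routine that, given $x$ and $f(x)$, either halts with a $(\delta,\epsilon)$-stationary point or returns a vector $d$, together with $f(x+d)$, such that
\[
\|d\|\le\ell\qquad\text{and}\qquad f(x+d)\le f(x)-h.
\]
Algorithm~\ref{alg:step} is an $(\epsilon\delta/8,\delta/2)$-procedure. The recursion below adds extrapolation tests to any such procedure. A single test is a pattern move in the sense of Hooke and Jeeves~\cite{HJ61}.

\begin{algo}[$\mathrm{Leap}(x,i)$, for an $(h,\ell)$-procedure $\Pi$ and a number $\eta\in(0,1)$]\label{alg:leap}
\leavevmode
\begin{itemize}[leftmargin=1.9cm,itemsep=1pt]
\item[\textbf{Step 0.}] If $i=0$, return $\Pi(x)$.
\item[\textbf{Step 1.}] Compute $a=\mathrm{Leap}(x,i-1)$.
\item[\textbf{Step 2.}] If $f(x+2a)\le f(x)-(1-\eta)2^ih$, return $2a$.
\item[\textbf{Step 3.}] Compute $b=\mathrm{Leap}(x+a,i-1)$ and return $a+b$.
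\end{itemize}
\end{algo}

The complete method nests this construction $J$ times.

\begin{algo}[Extrapolated gradient sampling]\label{alg:main}
\leavevmode
\begin{itemize}[leftmargin=1.9cm,itemsep=1pt]
\item[\textbf{Step 0.}] Set $x=0$ and $J=\lfloor(\log_2T/(2050\kappa^2))^{1/3}\rfloor$. Set $H=\lceil1024\kappa^2J^2\rceil$ and $\eta=1/\max\{2,2J\}$. For $0\le j\le J$, set $h_j=(1-\eta)^j2^{jH}\epsilon\delta/8$ and $\ell_j=2^{jH}\delta/2$.
\item[\textbf{Step 1.}] Let $\Pi_0$ be Algorithm~\ref{alg:step}. For $0\le j<J$, let $\Pi_{j+1}$ be $\mathrm{Leap}(\cdot,H)$ with $\Pi=\Pi_j$ and $h=h_j$.
\item[\textbf{Step 2.}] Repeat $x\leftarrow x+\Pi_J(x)$ until a sampling step halts.
\end{itemize}
\end{algo}

\section{Complexity}

We first analyze Algorithm~\ref{alg:main} and then prove the lower bound. The two subsections are independent.

\subsection{Upper bound}

The first lemma shows that a deep enough recursion always saves a quarter of the work.

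\begin{lemma}\label{lem:leap}
Let $f$ be $L$-Lipschitz and let $\Pi$ be an $(h,\ell)$-procedure. Then $\mathrm{Leap}(\cdot,i)$ is a $((1-\eta)2^ih,\,2^i\ell)$-procedure. If $i\ge4(L\ell/(\eta h))^2$, every call of it that returns a vector uses $\Pi$ at most $\frac34\,2^i$ times.
\end{lemma}
\begin{proof}
We assign a number $\lambda\in[0,1]$ to each call that returns. Set $\lambda=1$ if it returns at Step 0 and $\lambda=0$ if it returns at Step 2. If it returns at Step 3, set $\lambda=(\lambda_a+\lambda_b)/2$, where $\lambda_a$ and $\lambda_b$ belong to the two inner calls. We claim that the call uses $\Pi$ at most $(1+\lambda)2^{i-1}$ times and that its output $d$ satisfies
\begin{align}
f(x)-f(x+d)&\ge(1-\eta+\eta\lambda)\,2^ih,\label{eq:gain}\\
4^{-i}\|d\|^2&\le\ell^2-i\,(\eta\lambda h/L)^2.\label{eq:energy}
\end{align}
We argue by induction on $i$, the case $i=0$ being immediate. For a return at Step 2, inequality~\eqref{eq:gain} is the test itself. The other two claims follow from those for $a$.

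For a return at Step 3, the count and~\eqref{eq:gain} follow by addition. Since the test failed, \eqref{eq:gain} gives
\[
L\|a-b\|\ge f(x+2a)-f(x+a+b)\ge\eta\lambda\,2^ih.
\]
The identity $\|a+b\|^2=2\|a\|^2+2\|b\|^2-\|a-b\|^2$ now yields
\[
4^{-i}\|a+b\|^2\le\ell^2-(i-1)\Big(\frac{\eta h}{L}\Big)^2\,\frac{\lambda_a^2+\lambda_b^2}{2}-\Big(\frac{\eta\lambda h}{L}\Big)^2.
\]
As $(\lambda_a^2+\lambda_b^2)/2\ge\lambda^2$, this proves~\eqref{eq:energy}.

The first assertion of the lemma follows from~\eqref{eq:gain} and~\eqref{eq:energy}. Moreover, the right-hand side of~\eqref{eq:energy} is nonnegative. Hence $\lambda\le1/2$ when $i\ge4(L\ell/(\eta h))^2$, which gives the second assertion.
\end{proof}

The savings of the $J$ nested recursions multiply.

\begin{theorem}\label{theo:upper}
Let $\kappa\ge1$, $T\ge1$ and $f\in\mathcal F_n(L,\Delta)$. With probability one, Algorithm~\ref{alg:main} halts at a $(\delta,\epsilon)$-stationary point. Its expected number of oracle calls is at most
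\[
C\kappa^2T\exp\big(-c\Lambda^{1/3}\big).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:leap}, each $\Pi_j$ is an $(h_j,\ell_j)$-procedure. Since $(1-\eta)^J\ge1/2$, we have $L\ell_j/h_j\le8\kappa$. So $H\ge4(L\ell_j/(\eta h_j))^2$ for $0\le j<J$.

Give weight $20$ to each sampling step and weight $1$ to each test in Step 2 of Algorithm~\ref{alg:leap}. We claim that a call of $\Pi_j$ that returns has weight at most $q_j:=20(4/5)^j2^{jH}$. This holds for $j=0$. A returning call of $\Pi_{j+1}$ makes at most $\frac342^H$ calls of $\Pi_j$ and at most $2^H$ further tests. Since $q_j\ge20$, its weight is at most $2^H(\frac34q_j+1)\le q_{j+1}$.

Each returning call of $\Pi_J$ decreases $f$ by at least $2^{JH}\epsilon\delta/16$. There are thus at most $16T2^{-JH}$ such calls, and their total weight is at most $320(4/5)^JT$. The last call, which halts, contains at most $2^{JH}$ sampling steps and at most $2^{JH}$ tests. We have $J\le JH\le1025\kappa^2J^3\le\frac12\log_2T$, and therefore $2^{JH}\le\sqrt T\le2^{-J}T$.

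Altogether, there are at most $322(4/5)^JT$ sampling steps and tests. By Lemma~\ref{lem:step}, each has conditional expected cost at most $66\kappa^2$. The result follows because $J\ge c\Lambda^{1/3}-1$.
\end{proof}

\subsection{Lower bound}

Throughout this subsection, we fix an integer $K\ge2$ and a real number $A\ge2/K^2$, and we set $Z:=K^2(A+1)$. We shall construct functions with $L=O(1)$, $\Delta=O(A)$, and both $\delta$ and $\epsilon$ of order $1/K$. Thus $\kappa$ will be of order $K$ and $T$ of order $K^2A$. Until the last step, it is convenient to maximize.

The construction has three parts. The first is an unpredictable curve. The second turns this curve into a function, called a guide, whose variables are needed in nearly $K^2A$ successive stages. The third places each stage behind a lock that takes $K^2$ iterations to open.

\begin{center}\small
\begin{tabular}{|ll|}
\hline
\multicolumn{2}{|c|}{\textbf{Notation for the lower bound}}\\ \hline
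$K$: inverse slope and inverse radius & $A$: height of the guide\\
$Z$: bound on the size of the guide & $S$: number of stages\\
$P$: the curve & $a_1<a_2<\cdots$: its checkpoints\\
$\Phi$: the guide & $F$: the guide with locks\\
$\mu$: the value of a lock & $\theta\gg\rho\gg\tau$: small thresholds\\
\hline
\end{tabular}
\end{center}

We begin with the curve. It has speed at most $K$. Nevertheless, after any checkpoint it moves away at a linear rate from the span of the coordinates used so far.

\begin{lemma}\label{lem:curve}
There are odd integers $1=a_1<a_2<\cdots$, called checkpoints, and a curve $P:[0,\infty)\to\ell^2$ with the following properties.
\begin{itemize}[itemsep=1pt]
\item[$i)$] The curve is $K$-Lipschitz and vanishes on $[0,1]$. Each coordinate $P_I$ is nondecreasing and $1$-Lipschitz. For every integer $t$, at most $K^2t$ coordinates of $P(t)$ are nonzero.
\item[$ii)$] For every checkpoint $a$ and every $t>a$, some coordinate satisfies $P_I(a)=0$ and $P_I(t)\ge(t-a)/32$.
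\item[$iii)$] For every $X\ge1$, at least $\frac14X^{1-1/K^2}$ checkpoints lie in $[1,X]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $m=K^2$. By digit $p$ of a time $t\ge0$ we mean the binary digit of weight $2^p$ in $\lfloor t\rfloor$. The \emph{rank} of $t$ is the largest $p\in\{0,m,2m,\dots\}$ for which digit $p$ equals one. If there is no such $p$, then $t$ has no rank. The checkpoints are the integers of rank $0$.

The coordinates are indexed by the dyadic intervals $I=[j2^i,(j+1)2^i)$ with integers $i\ge1$ and $j\ge0$. Let $p(I)$ be the multiple of $m$ with $p(I)<i\le p(I)+m$. Define $P_I(t)$ as the measure of the set of times in $I\cap[0,t]$ that have rank $p(I)$. Between two consecutive integers, at most $m$ coordinates move, and they move with unit speed. The times in $[0,1)$ have no rank. This proves $i)$.

For $iii)$, let $2^i\le X<2^{i+1}$. The case $i=0$ is clear. For $i\ge1$, the number of checkpoints below $2^i$ is $2^{i-\lceil i/m\rceil}\ge\frac12(X/2)^{1-1/m}$.

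To prove $ii)$, we first establish the following claim.
\begin{quote}
Let $e$ be an odd multiple of $2^p$ that has rank $p$. Let $t>e$, and suppose that no time in $[e,t)$ has a higher rank. Then $P_I(e)=0$ and $P_I(t)\ge(t-e)/8$ for some $I$.
\end{quote}
If $t-e\le2^{p+3}$, take $I=[e-2^p,e+2^p)$, for which $P_I(e)=0$ and $P_I(t)=\min\{t-e,2^p\}$. Otherwise, choose a dyadic interval $I\subset[e,t)$ of length greater than $(t-e)/4>2^{p+1}$. Digit $p+m$ vanishes on $[e,t)$, so the length of $I$ is at most $2^{p+m}$. Hence $p(I)=p$. On $[e,t)$, the rank is $p$ exactly when digit $p$ is one. This happens on half of $I$, which proves the claim.

Now let $a$ be a checkpoint and $t>a$. Let $p$ be the highest rank on $[a,t)$, and let $e$ be the first time in this interval with rank $p$. If $p=0$, then $e=a$. If $p>0$, the digits $p,p+m,\dots$ of $a$ vanish, so $e$ is the first multiple of $2^p$ after $a$. In both cases,
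\begin{equation}\label{eq:first}
e\text{ is an odd multiple of }2^p,\qquad e-a\le2^p,\qquad\text{all times in }[e,e+2^p)\text{ have rank }p.
\end{equation}
If $t-e\ge(t-a)/2$, the claim gives $ii)$. Otherwise, $e-a>(t-a)/2$. Apply the same definitions to $[a,e)$ to obtain a rank $p'<p$ and a time $e'$. By~\eqref{eq:first} for $p'$ and $e'$, we have $e-e'\ge2^{p'}\ge e'-a$. Thus $e-e'\ge(e-a)/2\ge(t-a)/4$. The claim, applied to $[e',e)$, gives a coordinate with $P_I(a)=P_I(e')=0$ and $P_I(t)\ge P_I(e)\ge(t-a)/32$.
\end{proof}

The next definition describes a function that can always be increased using only the stages already reached and one more. When the variables are divided into numbered stages, $y_{\ge s}$ denotes the subvector formed by the stages $s,s+1,\dots$.

\begin{definition}[Guide]\label{def:guide}
A guide with $S$ stages is a function $\Phi:\R^M\to\R$ with $M\le Z$, together with a partition of its variables into nonempty stages $1,\dots,S$, such that the following hold.
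\begin{itemize}[itemsep=1pt]
\item[$i)$] The function $\Phi$ is $323$-Lipschitz, $\Phi(0)=0$ and $\sup\Phi\le A$. As a function of any single variable, it is nondecreasing, and it is constant on $[Z,\infty)$.
\item[$ii)$] For every $\bar y$ with $\|\bar y_{\ge S}\|\le1/(64K)$, there are a stage $s$ and a unit vector $v\ge0$, vanishing on the stages after $s$, such that
\begin{itemize}
\item[$a)$] $s=1$ or $\|\bar y_{\ge s-1}\|\ge1/(64K)$;
\item[$b)$] $\dd\Phi(y;v)\ge1/(3K)$ for all $y\in\B(\bar y,10^{-4}/K)$.
\end{itemize}
\end{itemize}
\end{definition}

From now on, $\chi:\R\to\R$ is a fixed odd $C^\infty$ function whose derivative $\omega:=\chi'$ takes values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. So $|\chi|\le2$, and $\chi(t)=t$ on $[-1,1]$.

\begin{lemma}\label{lem:guide}
There is a guide with $S\ge\frac1{40}(K^2A)^{1-1/K^2}$ stages.
\end{lemma}
\begin{proof}
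Suppose first that $A<10$. Let $S=\min\{K^2,\lfloor K^2A/2\rfloor\}$, which is at least $K^2A/10$. Define
\[
\Phi(y)=K^{-2}\sum_{s=1}^S\chi(Ky_s),
\]
with one variable per stage. Condition $i)$ of Definition~\ref{def:guide} is clear. For $ii)$, let $s$ be the first index with $|\bar y_s|\le1/(2K)$, and let $v$ be the $s$-th coordinate vector. Then $a)$ holds by the choice of $s$, and $\dd\Phi(y;v)=1/K$ throughout the ball in $b)$.

\smallskip
\emph{The function for $A\ge10$.} Let $a_1,\dots,a_N$ be the checkpoints in $[1,A/10]$. We use $P$ only on $[0,a_N+2]$, and we discard the coordinates that vanish on this interval. The variables are $y=(u,w)$. The vector $u$ has one entry for each remaining coordinate of $P$. The vector $w$ has entries $w_{r,i}$ with $1\le r\le N$ and $1\le i\le K^2$. In total, $M\le K^2(a_N+2+N)\le Z$.

The \emph{group} of $u_I$ is the largest $r\le N$ with $P_I(a_r)=0$. No group is empty, by Lemma~\ref{lem:curve}~$ii)$ with $t=a_r+1$. We write $u_{[r]}$ for the subvector formed by the groups $r,\dots,N$. The stages are ordered as follows. For $r=1,\dots,N$, we list the $K^2$ one-variable stages $w_{r,1},\dots,w_{r,K^2}$ and then group $r$ as a single stage. So $S=N(K^2+1)$, and Lemma~\ref{lem:curve}~$iii)$ gives the required bound on $S$.

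Let $\beta(t)=(2-|t|)^+$ and define
\begin{align*}
G(u)&=\min\Big\{a_N+1,\ \min_{1\le r\le N}\big(a_r+32\|u_{[r]}^+\|\big)\Big\},\\
W_r(w)&=K^{-2}\sum_{i=1}^{K^2}\chi(Kw_{r,i}),\\
\Psi(t,u,w)&=5t-\frac1K\big\|(P(t+1)-u)^+\big\|+\sum_{r=1}^N\beta(t-a_r)W_r(w),\\
\Phi(u,w)&=\Psi(G(u),u,w)-\Psi(1,0,0).
\end{align*}
The value $G(u)$ measures how far along the curve the point $u$ has advanced. The second term of $\Psi$ draws $u$ towards the point one time unit further ahead.

\smallskip
\emph{Condition $i)$.} The function $G$ is nondecreasing and $32$-Lipschitz, with values in $[1,a_N+1]$ and $G(0)=1$. Each $W_r$ is nondecreasing and $1$-Lipschitz, with $|W_r|\le2$. The checkpoints are at least $2$ apart. So at most two of the numbers $\beta(t-a_r)$ are nonzero, and their sum is at most $2$.

As functions of $t$, the second and third terms of $\Psi$ therefore have Lipschitz constants $1$ and $4$. Hence $\Psi$ is nondecreasing and $10$-Lipschitz in $t$. It is also nondecreasing and $1$-Lipschitz in $u$, and nondecreasing and $2$-Lipschitz in $w$. Consequently, $\Phi$ is nondecreasing and $323$-Lipschitz. Since $\Psi(1,0,0)\ge4$, we get $\sup\Phi\le5(a_N+1)\le A$.

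If $u_I\ge Z\ge a_N+2$, the terms of $G$ that involve $u_I$ exceed $a_N+1$, and $P_I(G(u)+1)\le u_I$. So $\Phi$ is constant in $u_I$ on $[Z,\infty)$. The same is clear for the entries of $w$.

\smallskip
\emph{Condition $ii)$.} Let $\bar y=(\bar u,\bar w)$ satisfy $\|\bar u_{[N]}\|\le1/(64K)\le1/128$. Let $r$ be the first index with $\|\bar u_{[r]}\|\le1/128$, and put $\bar t=G(\bar u)$. Then
\begin{equation}\label{eq:tbar}
\bar t\le a_r+\tfrac14,\qquad\text{and}\qquad r=1\ \text{ or }\ \|\bar u_{[r-1]}\|>\tfrac1{128}\ge\tfrac1{64K}.
\end{equation}
Define the deficit $q(u)=(P(G(u)+1)-u)^+$. It cannot be small at $\bar u$. Indeed, $\bar t<a_N+1$, so $\bar t=a_j+32\|\bar u_{[j]}^+\|$ for some $j$. We have $0\le P(\bar t+1)\le q(\bar u)+\bar u^+$, and Lemma~\ref{lem:curve}~$ii)$ gives
\begin{equation}\label{eq:deficit}
\|q(\bar u)\|\ge\|P(\bar t+1)_{[j]}\|-\|\bar u_{[j]}^+\|\ge\frac{\bar t+1-a_j}{32}-\frac{\bar t-a_j}{32}=\frac1{32}.
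\end{equation}
For $y=(u,w)\in\B(\bar y,10^{-4}/K)$, we also have
\begin{equation}\label{eq:ball}
|G(u)-\bar t|\le\tfrac1{100}\qquad\text{and}\qquad\|q(u)-q(\bar u)\|\le(32K+1)\,\frac{10^{-4}}{K}\le\tfrac1{256}.
\end{equation}
We distinguish three cases.

\emph{Case 1: $\bar t>a_r-1$ and $|\bar w_{r,i}|\le1/(2K)$ for some $i$.} Take the first such $i$. Let $s$ be the stage of $w_{r,i}$ and $v$ its coordinate vector. Condition $a)$ follows from the choice of $i$ if $i>1$, and from~\eqref{eq:tbar} if $i=1$. By~\eqref{eq:tbar} and~\eqref{eq:ball}, $\dd\Phi(y;v)=\beta(G(u)-a_r)/K\ge1/(3K)$ on the ball.

\emph{Case 2: $\bar t>a_r-1$ and $|\bar w_{r,i}|>1/(2K)$ for all $i$.} Let $s$ be the stage of group $r$. The preceding stage is $w_{r,K^2}$, so $a)$ holds. By~\eqref{eq:tbar}, $\bar t+1<a_r+2$, so $P(\bar t+1)$ vanishes on the groups after $r$.

\emph{Case 3: $\bar t\le a_r-1$.} Let $s$ be the stage of $w_{r,1}$. Condition $a)$ follows from~\eqref{eq:tbar}, and $P(\bar t+1)$ vanishes on the groups $r,\dots,N$.

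In Cases 2 and 3, it remains to choose $v$. Let $\hat q$ be $q(\bar u)$ with the entries in the stages after $s$ replaced by zero. These entries belong to the groups $r,\dots,N$, and $P(\bar t+1)$ vanishes on them. So $\|\hat q-q(\bar u)\|\le1/128$. By~\eqref{eq:deficit} and~\eqref{eq:ball}, we get $\|\hat q\|\ge3/128$ and $\|q(u)-\hat q\|\le3/256\le\|\hat q\|/2$ on the ball.

Take $v=(\hat q/\|\hat q\|,0)$. Moving along $v$ does not decrease $G$, and $\Psi$ is nondecreasing in $t$. We may therefore freeze $t=G(u)$ to obtain
\[
\dd\Phi(y;v)\ge\frac1K\,\frac{\ip{q(u)}{\hat q}}{\|q(u)\|\,\|\hat q\|}\ge\frac1K\cdot\frac{1/2}{3/2}=\frac1{3K}.\qedhere
\]
\end{proof}

The gradients of a guide may reveal many stages at once. We now prevent this by a perturbation that is very small in value. It makes the function flat in the variables of a stage, near zero, until a lock has been opened. While the lock is closed, its own $K^2$ variables supply the ascent. They appear in the gradient one at a time, each with unit slope. A convex combination of $K^2$ orthonormal vectors has norm at least $1/K$, which is the size we need.

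\begin{lemma}\label{lem:lock}
Suppose that there is a guide with $S$ stages. Then there are a function $F:\R^D\to\R$ with $D\le2Z^2$, a partition of its variables into $B=S(K^2+1)$ nonempty ordered blocks, and a number $\tau$ with $cZ^{-9}\le\tau\le10^{-6}Z^{-9}$, such that the following hold.
\begin{itemize}[itemsep=1pt]
\item[$i)$] The function $F$ is $400$-Lipschitz, $F(0)=0$ and $\sup F\le2A$. Moreover, $\ip{\nabla F(p)}{p}\le800Z^3$ wherever $F$ is differentiable.
\item[$ii)$] If all entries of $p$ in the blocks $t,\dots,B$ lie in $[-\tau,\tau]$, then $F(p)$ does not change when the blocks $t+1,\dots,B$ are set to zero.
\item[$iii)$] If all entries of $\bar p$ in block $B$ lie in $[-\tau,\tau]$, there is a unit vector $\hat v$ with $\dd F(p;\hat v)\ge1/(6K)$ for all $p\in\B(\bar p,10^{-4}/(2K))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Phi$ be the guide. Set $k=K^2$, $\theta=c_0Z^{-3}$, $\rho=\theta^2$ and $\tau=\theta^3$, where $c_0$ is a sufficiently small absolute constant.

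\smallskip
\emph{The lock.} For $z\in\R^k$, let $b_l=2(l-1)\tau$ and $\mu^1=z_1$. For $l=2,\dots,k$, let $\mu^l$ be the point of $[z_l-b_l,z_l+b_l]$ nearest to $\mu^{l-1}$. Define $\mu(z)=\mu^k$. This is a discrete form of the play operator of hysteresis theory~\cite{KP89}.

The function $\mu$ is continuous and piecewise affine, with pieces of the form $z_l\pm b_l$. It is therefore $1$-Lipschitz, and $\mu(z+\sigma\mathbf 1)=\mu(z)+\sigma$ for all $\sigma\in\R$. Furthermore,
\begin{equation}\label{eq:lock}
|z_l|,\dots,|z_k|\le\tau\quad\Longrightarrow\quad\mu(z)=\mu^l\ \text{ and }\ |\mu(z)|\le2k\tau\le\rho.
\end{equation}
Indeed, in this situation $|\mu^l|\le b_l+\tau\le b_{l'}-\tau$ for all $l'>l$. So $\mu^l$ already lies in all the later intervals.

\smallskip
\emph{The function.} For $y\in\R^M$, set $\pi_0=0$ and
\[
\pi_s=\prod_{j\text{ in the stages }s,\dots,S}\omega(y_j/\theta),\qquad s=1,\dots,S.
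\]
Thus $0=\pi_0\le\pi_1\le\dots\le\pi_S\le1$. Given also real numbers $\mu_1,\dots,\mu_S$, define $Y\in\R^M$ and $E\in\R$ by
\[
Y_j=y_j-\pi_s\,\omega(\mu_s/\rho)\,\tau\chi(y_j/\tau)\quad(j\text{ in stage }s),\qquad
E=\sum_{s=1}^S(\pi_s-\pi_{s-1})\,\rho\,\chi(\mu_s/\rho).
\]
We attach a vector $z^s\in\R^k$ to each stage $s$, substitute $\mu_s=\mu(z^s)$, and set
\[
F(y,z^1,\dots,z^S)=\Phi(Y)+E.
\]
The number of variables is $D=M+Sk\le2Z^2$. The blocks are ordered as follows. For $s=1,\dots,S$, we list the one-variable blocks $z^s_1,\dots,z^s_k$ and then stage $s$ of $y$ as a single block.

Regard $(Y,E)$ as a smooth function of $(y,\mu_1,\dots,\mu_S)$. The partial derivatives of $\pi_s$ are $O(1/\theta)$, and $\tau/\rho=\rho/\theta=\theta$. Hence every first-order partial derivative of $(Y,E)$ is $O(Z\theta)$, apart from the principal terms
\begin{equation}\label{eq:principal}
\frac{\partial Y_j}{\partial y_j}=1-\pi_s\,\omega(\mu_s/\rho)\,\omega(y_j/\tau)+O(Z\theta),\qquad
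\frac{\partial E}{\partial\mu_s}=(\pi_s-\pi_{s-1})\,\omega(\mu_s/\rho).
\end{equation}
There are at most $2Z$ arguments. So the $O(Z\theta)$ terms form a matrix of norm $O(Z^2\theta)=O(c_0/Z)$.

\smallskip
\emph{Proof of $i)$.} The principal terms for $Y$ lie in $[0,1]$. Those for $E$ are nonnegative and have sum at most $1$. So $F$ has Lipschitz constant $324+O(c_0)\le400$. Also, $F(0)=0$ and $\sup F\le A+2\rho\le2A$.

Next, consider $F$ as a function of a single variable. If $|y_j|\ge1$, then $\omega(y_j/\theta)=0$. In that case $Y_j=y_j$, and neither $E$ nor the other entries of $Y$ vary with $y_j$. If $|z^s_l|\ge1$, then on any affine piece where $\mu_s$ varies with $z_l^s$ we have $|\mu_s|\ge1-b_l>2\rho$. There, $Y$ and $E$ do not vary with $\mu_s$. Hence, in each single variable, $F$ is nondecreasing on $(-\infty,-1]$ and constant on $[Z,\infty)$. Each of the $D$ terms of $\ip{\nabla F(p)}{p}$ is therefore at most $400Z$.

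\smallskip
\emph{Proof of $ii)$.} Let block $t$ be either stage $s$ or an entry of $z^s$. All entries of $y_{\ge s}$ lie in $[-\tau,\tau]$. So $\pi_{s'}=1$ for $s'\ge s$, and none of the numbers $\pi_{s'}$ depends on $y_{\ge s}$. The terms of $E$ with $s'>s$ vanish. By~\eqref{eq:lock}, we have $\omega(\mu_{s'}/\rho)=1$ for $s'>s$, so $Y$ vanishes on the stages after $s$. This proves the assertion when block $t$ is stage $s$.

If block $t$ is $z^s_l$, then~\eqref{eq:lock} also shows that $\mu_s$ depends only on $z^s_1,\dots,z^s_l$ and that $|\mu_s|\le\rho$. So $Y$ vanishes on stage $s$ as well, and the assertion follows.

\smallskip
\emph{Proof of $iii)$.} Let $\bar y$ be the $y$-part of $\bar p$. Since $\|\bar y_{\ge S}\|\le\tau\sqrt Z\le1/(64K)$, Definition~\ref{def:guide} provides a stage $s$ and a vector $v$. Let $V\in\R^D$ be equal to $Kv$ on $y$, to $\mathbf 1$ on $z^s$, and to zero elsewhere. Then $\|V\|=\sqrt2K$. Along $V$, the value $\mu_s$ increases with unit speed and the other lock values are constant.

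Fix $p$ in the ball, with $y$-part $y$. If $s>1$, condition $a)$ gives $\|y_{\ge s-1}\|\ge1/(100K)$. So one entry of $y_{\ge s-1}$ exceeds $2\theta$ in absolute value. In all cases, therefore, $\pi_{s'}=0$ for $s'<s$. Put $\alpha=\pi_s\,\omega(\mu_s/\rho)\in[0,1]$.

Recall that $v\ge0$ vanishes after stage $s$. By~\eqref{eq:principal}, the derivative of $Y$ along $V$ is componentwise at least $(1-\alpha)Kv$, up to an error vector of norm $O(c_0)$. The derivative of $E$ along $V$ is $\alpha+O(c_0)$. Moreover, $\|Y-y\|\le2\tau\sqrt Z$, so $Y\in\B(\bar y,10^{-4}/K)$. Since $\Phi$ is Lipschitz and nondecreasing, condition $b)$ gives
\[
\dd F(p;V)\ge(1-\alpha)K\,\dd\Phi(Y;v)+\alpha-O(c_0)\ge\frac{1-\alpha}3+\alpha-O(c_0)\ge\frac14.
\]
As $4\sqrt2<6$, the vector $\hat v=V/\|V\|$ has the required property.
\end{proof}

We now embed $F$ in $\R^n$. Let $U$ be an $n\times D$ matrix with orthonormal columns, and let $R=10^8Z^4$. Fix a $C^\infty$ probability density $\varphi$ on $\R^n$ supported in $\B(0,\tau/4)$. Define
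\begin{equation}\label{eq:hard}
\tilde f_U(x)=\max\big\{-F(U^\top x),\ 800\|x\|-R\big\},\qquad f_U=\tilde f_U*\varphi.
\end{equation}
Since $|F(p)|\le400\|p\|$, the second term attains the maximum whenever $\|x\|\ge R/400$. So distant queries carry no information about $U$. The last lemma checks that this term creates no stationary points that are easy to find.

\begin{lemma}\label{lem:embed}
The function $f_U$ is $C^\infty$, has bounded level sets and belongs to $\mathcal F_n(800,3A)$. Suppose that $\|x\|>R$, or that all entries of $U^\top x$ in block $B$ lie in $[-\tau,\tau]$. Then $x$ is not a $(10^{-5}/K,\,1/(40K))$-stationary point of $f_U$.
\end{lemma}
\begin{proof}
The function $\tilde f_U$ is coercive and $800$-Lipschitz, with $\tilde f_U(0)=0$ and $\tilde f_U\ge-2A$. The convolution changes its values by at most $200\tau\le A$. This proves the first assertion.

Let $\Omega=\B(x,10^{-4}/(2K))$. The gradients of $f_U$ on $\B(x,10^{-5}/K)$ are averages of gradients of $\tilde f_U$ on $\Omega$. It is thus enough to find $d$ such that
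\begin{equation}\label{eq:goal}
\|d\|\le3\qquad\text{and}\qquad\ip{\nabla\tilde f_U(x')}{d}\le-\frac1{12K}\quad\text{for almost every }x'\in\Omega,
\end{equation}
because every convex combination of those gradients then has norm at least $1/(36K)$. At almost every $x'$, both terms of the maximum in~\eqref{eq:hard} are differentiable and $\nabla\tilde f_U(x')$ is one of the vectors
\[
g_1=-U\nabla F(U^\top x'),\qquad g_2=800\,x'/\|x'\|.
\]
If $\|x\|\ge R/1600$, put $\hat x=x/\|x\|$ and note that $\ip{g_2}{\hat x}\ge600$ on $\Omega$.

If $\|x\|>R$, only $g_2$ occurs, and $d=-\hat x$ satisfies~\eqref{eq:goal}. Otherwise, Lemma~\ref{lem:lock}~$iii)$ provides a unit vector $\hat v$ with $\ip{g_1}{U\hat v}\le-1/(6K)$ on $\Omega$. If $\|x\|<R/1600$, the second term of the maximum is below $-2A$ on $\Omega$. Then only $g_1$ occurs, and we take $d=U\hat v$.

In the remaining case, take $d=U\hat v-2\hat x$, so that $\ip{g_2}{d}\le-400$. By Lemma~\ref{lem:lock}~$i)$,
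\[
\ip{g_1}{\hat x}=\frac{\ip{g_1}{x'}+\ip{g_1}{x-x'}}{\|x\|}\ge-\frac{800Z^3+400}{R/1600}\ge-\frac1{24K}.
\]
Hence $\ip{g_1}{d}\le-1/(12K)$, which completes the proof.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{theo:lower}
There are absolute constants $c,C>0$ with the following property. Suppose that $\kappa\ge C$, $T\ge C$ and $n\ge(\kappa T)^C$. Then there is a probability distribution on the $C^\infty$ functions in $\mathcal F_n(L,\Delta)$ with bounded level sets such that the following holds for every local oracle. Any randomized algorithm that performs at most
\[
c\,\kappa^2\,T^{1-C/\kappa^2}=c\,\exp(-C\Lambda)\,\frac{\Delta L^2}{\delta\epsilon^3}
\]
iterations, with at most $\exp(\sqrt n)$ queries in each, outputs a $(\delta,\epsilon)$-stationary point with probability at most $\exp(-\sqrt n)$.
\end{theorem}
\begin{proof}
Choose
\[
K=\lfloor\kappa/32000\rfloor\qquad\text{and}\qquad A=T/(1.2\cdot10^7K^2).
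\]
For $C$ large, we have $K\ge2$, $A\ge2/K^2$ and $Z\le\kappa^2+T$. Lemmas~\ref{lem:guide} and~\ref{lem:lock} give a function $F$ whose number of blocks satisfies
\[
B-1\ge K^2S\ge c\,\kappa^2\,T^{1-C/\kappa^2}.
\]
Let $\sigma=10^5K\delta$. By Lemma~\ref{lem:embed}, the function $x\mapsto40K\epsilon\sigma f_U(x/\sigma)$ belongs to $\mathcal F_n(L,\Delta)$. A point $x$ is $(\delta,\epsilon)$-stationary for it exactly when $x/\sigma$ is $(10^{-5}/K,1/(40K))$-stationary for $f_U$. So it suffices to consider algorithms that run on $f_U$ for $B-1$ iterations.

We draw $U$ uniformly among the matrices with orthonormal columns, and we divide its columns into blocks in the same way as the variables of $F$. After conditioning on the seed, we may assume that the algorithm is deterministic. We regard its output as the only query of iteration $B$.

Let $U_t$ be the matrix $U$ with the columns in the blocks $t+1,\dots,B$ replaced by zero, and define $f_{U_t}$ by~\eqref{eq:hard}. Consider the simulated run in which the queries of iteration $t$ are answered using $f_{U_t}$. In this run, the queries of iteration $t$ depend only on the blocks $1,\dots,t-1$ of $U$.

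Given these blocks, each remaining column $u$ is uniform on the unit sphere of a subspace of dimension at least $n-D$. For a uniform unit vector $u$ in dimension $n'$ and a fixed vector $x$, the probability that $|\ip{u}{x}|>\gamma\|x\|$ is at most $2\exp(-n'\gamma^2/2)$; see~\cite[Lemma 2.2]{BAL97}. Call $U$ \emph{good} if
\[
|\ip{u}{x}|\le\tau/2
\]
for every $t\le B$, every simulated query $x$ of iteration $t$ with $\|x\|\le R$, and every column $u$ in the blocks $t,\dots,B$. By the union bound, $U$ fails to be good with probability at most
\[
2D^2\exp(\sqrt n)\,\exp\Big(-\frac{(n-D)\tau^2}{8R^2}\Big).
\]
The numbers $D$, $R$ and $1/\tau$ are bounded by fixed polynomials in $Z$. So this probability is at most $\exp(-\sqrt n)$ when $n\ge(\kappa T)^C$ and $C$ is large.

Suppose that $U$ is good, and let $x$ be a simulated query of iteration $t$. We claim that $\tilde f_U=\tilde f_{U_t}$ on $\B(x,\tau/2)$. If $\|x\|\le R$, this follows from Lemma~\ref{lem:lock}~$ii)$. If $\|x\|>R$, both functions equal $800\|\cdot\|-R$ on this ball. Hence $f_U=f_{U_t}$ on $\B(x,\tau/4)$, and a local oracle gives the same answer at $x$ for both functions. By induction on $t$, the true run coincides with the simulated one.

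Consequently, the output $x$ either satisfies $\|x\|>R$ or has all entries of $U^\top x$ in block $B$ bounded by $\tau/2$ in absolute value. By Lemma~\ref{lem:embed}, it is not stationary.
\end{proof}

Combining the two theorems, we obtain the statement announced in the introduction.

\begin{corollary}\label{cor:main}
The bounds~\eqref{eq:main} hold whenever $\kappa\ge C$ and $T\ge C$. On any set of such parameters,
\[
Q=\Theta\!\left(\frac{\Delta L^2}{\delta\epsilon^3}\right)\qquad\text{if and only if}\qquad\frac{\epsilon^2}{L^2}\,\log\frac{\Delta}{\delta\epsilon}\ \text{ is bounded.}
\]
\end{corollary}
\begin{proof}
The lower bound follows from Theorem~\ref{theo:lower}. For the upper bound, stop Algorithm~\ref{alg:main} after three times the number of calls in Theorem~\ref{theo:upper} and apply Markov's inequality. The equivalence is immediate from~\eqref{eq:main}.
\end{proof}

\begin{remark}
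A smooth function is a finite max-function with one piece. So Theorem~\ref{theo:lower} applies to the class studied in~\cite{HSS18}, and to methods that sample $n+1$ or more gradients and function values per iteration. It does not conflict with fast local convergence, because local rates involve constants, such as bounds on second derivatives, that are not controlled by $L$ and $\Delta$.
\end{remark}

\section{Conclusions}

In high dimension, the optimality certificate of gradient sampling costs $\Theta(\Delta L^2\delta^{-1}\epsilon^{-3})$ evaluations exactly when $\log(\Delta/(\delta\epsilon))=O(L^2/\epsilon^2)$. In this range, exact function values, derivatives of all orders and large parallel samples do not improve on the rate that noisy gradients already achieve. Any acceleration there must use more than Lipschitz continuity, or must depend on the dimension.

For smaller sampling radii, extrapolation guided by function values is asymptotically faster. The gain is limited: for fixed small $\epsilon/L$, Theorem~\ref{theo:lower} shows that the cost still grows at least like $\delta^{-(1-C\epsilon^2/L^2)}$. We have not optimized any constants. The purpose of Algorithm~\ref{alg:main} is to locate the threshold, and we do not propose it as a practical method.

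Two questions remain open:
\begin{itemize}[itemsep=1pt]
\item as $\Lambda\to\infty$, the best possible speedup lies between $\exp(c\Lambda^{1/3})$ and $\exp(C\Lambda)$, up to constant factors; what is its true order?
\item our hard instances need a dimension polynomial in $\kappa$ and $T$; what is the smallest dimension in which the lower bound holds?
\end{itemize}

\section*{Appendix}

We prove Lemma~\ref{lem:step}, following the argument of~\cite{DDLPY22,ZLJSJ20}. Given the past, each sampled point has a density, so $f$ is differentiable there with probability one. Each sampled point lies in $\B(x,\delta)$. Hence $g\in\overline\partial_\delta f(x)$ and $\|g\|\le L$ at all times.

Consider an execution of Step 3, and let $g'=\nabla f(x+\xi+td)$. All expectations are conditional on the past. By Fubini's theorem and the failure of the test in Step 2,
\[
\E\ip{g'}{d}=\E\,[f(x+\xi+d)-f(x+\xi)]\ge-\frac{\epsilon\delta}8-2L\,\frac{\delta}{16\kappa}=-\frac{\epsilon\delta}4.
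\]
Since $\|g\|>\epsilon$, this gives $\E\ip{g'}{g}\le\epsilon\|g\|/2\le\|g\|^2/2$. Let $g_+$ be the updated vector. Comparing it with $g+\alpha(g'-g)$ for $\alpha=\|g\|^2/(8L^2)$, we get
\[
\E\|g_+\|^2\le\|g\|^2-\alpha\|g\|^2+4L^2\alpha^2=\|g\|^2-\frac{\|g\|^4}{16L^2}.
\]
The function
\[
\psi(s)=\int_0^s\frac{16L^2}{\max\{t,\epsilon^2\}^2}\,\dd t
\]
is increasing and concave, with $0\le\psi\le32\kappa^2$. Its tangent line at $\|g\|^2>\epsilon^2$ yields
\[
\E\,\psi(\|g_+\|^2)\le\psi(\|g\|^2)-1.
\]
Summing over the executions of Step 3 shows that their expected number is at most $32\kappa^2$. The expected number of oracle calls is therefore at most $2+64\kappa^2\le66\kappa^2$.\hfill$\square$

\end{document}
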